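\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\ind}{index}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\vol}{vol}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Rinv}{\mathcal{R}^{\mathrm{inv}}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}

\title{A converse to the Gromov--Lawson relative index theorem:\\
the space of metrics with invertible Dirac operator}
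\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Consider a complete, connected spin manifold of dimension $n\geq 3$ whose Dirac operator is invertible at infinity, for example a closed one. We prove that a compactly supported change of metric can make the operator invertible if and only if its index vanishes, and that the metrics achieving this then form a classifying space for real $K$-theory. Coefficients in group $C^*$-algebras are allowed. In particular, the Rosenberg index is the only obstruction to a spectral gap on the universal cover of a closed manifold, and the relative index is a complete isotopy invariant of metrics without harmonic spinors. We also show that on a closed manifold, a finite part of the Dirac spectrum can be prescribed with multiplicities, subject only to Clifford symmetry and the index theorem. So every closed spin manifold of dimension at least $3$ has metrics with arbitrarily many harmonic spinors. These results follow from the fact that every compact perturbation of the Dirac operator with the right symmetries is a norm resolvent limit of Dirac operators of metrics.
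\end{abstract}

\tableofcontents

\section{Introduction}

Let $(M,g_0)$ be a complete, connected spin manifold of dimension $n$, and let $D_{g_0}$ be its Dirac operator. If $D_{g_0}^2$ has a positive lower bound outside a compact set, then $D_{g_0}$ has an index. Gromov and Lawson \cite{GL} described how this index changes when $M$ is modified on a compact set. Hochs and Wang \cite{HW} computed the index itself for warped product ends, as a local integral plus a contribution from infinity.

Such indices are used as obstructions. If the index is nonzero, then no metric $g$ that equals $g_0$ near infinity has an invertible Dirac operator $D_g$. If two metrics on a closed manifold have invertible Dirac operators, then their relative index, defined on a cylinder, obstructs a path of such metrics between them. We ask whether index theory finds \emph{all} obstructions.

For the existence question on closed manifolds, without coefficients, the answer is yes. This is due to Ammann, Dahl and Humbert \cite{ADH}, following Maier \cite{Maier} and B\"ar and Dahl \cite{BD}. About the topology of the space $\Rinv$ of metrics with invertible Dirac operator, there are partial results. Dahl \cite{Dahl08} showed that it is disconnected in certain dimensions, and Ammann and Dahl \cite{AD} that it is connected, if nonempty, in dimensions $2$ and $4$. Gro{\ss}e and Pederzani \cite{GP} proved surgery invariance of its homotopy type. For $n \geq 6$, nonzero homotopy classes were found by Crowley, Schick and Steimle \cite{CSS} and, in the presence of positive scalar curvature, by Botvinnik, Ebert and Randal-Williams \cite{BERW}.

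The opposite question is how large the kernel of $D_g$ can be made. B\"ar conjectured that every closed spin manifold of dimension $n\geq 3$ has a metric with a nonzero harmonic spinor. This was proved by Hitchin \cite{Hitchin} for $n\equiv 0,\pm1 \bmod 8$, by B\"ar \cite{Baer} for $n \equiv 3 \bmod 4$, and in \cite{CSS} for $n\geq 6$. Hitchin found kernels of unbounded dimension on $S^3$, and the same has been expected in general. Dahl \cite{Dahl05} showed that finitely many simple, nonzero eigenvalues can be prescribed, and left the case of multiplicities open.

We settle these questions for all $n \geq 3$. The Dirac operator may be twisted by a flat bundle whose holonomy generates a real $C^*$-algebra $A$, such as $\R$ or a group $C^*$-algebra. The main result, Theorem \ref{thm main}, says that $\Rinv$ is nonempty precisely if the index in $KO_n(A)$ is zero, and that in this case
\begin{equation}\label{eq intro}
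\pi_k(\Rinv) \cong KO_{n+k+1}(A)\qquad\text{for all } k \geq 0.
\end{equation}
No assumption on the fundamental group is made. Theorem \ref{thm spectrum} says that Clifford symmetry and the index theorem are the only constraints on a finite part of the spectrum, including the kernel.

Both results rest on Theorem \ref{thm approx}: if $B$ is a compact operator with the same symmetries as $D_g$, then there are metrics $g'$ such that
\begin{equation}\label{eq intro approx}
\bigl\| (D_{g'}-i)^{-1} - (D_g+B-i)^{-1} \bigr\|
\end{equation}
is as small as we like, and this can be done in families. The metric $g'$ is built in two steps.
\begin{itemize}
\item A neck of radius $\rho$ between points $x,y\in M$ couples the values of a spinor at $x$ and $y$, with strength $\rho^{n-1}$, through an odd element of the Pin group. These elements span the odd part of the Clifford algebra. So a large number of small necks can reproduce any $B$.
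\item The necks change the topology of $M$. A surgery along a circle through each neck restores it. Because of a rotational symmetry, this has little effect on the resolvent, and the whole modification can be switched on continuously.
\end{itemize}

Several ingredients have precedents. For the scalar Laplacian, it is known that many small handles lead to nonlocal limit operators; see for example \cite{BK}. That thin surgeries of codimension at least two do not create harmonic spinors is the idea of \cite{BD} and \cite{ADH}; we prove the version we need directly. The fixed point argument in Section \ref{sec spectrum} follows Colin de Verdi\`ere's work \cite{CdV} on the Laplacian.

\section{The main result}

In all that follows, $M$ is a connected spin manifold without boundary, of dimension $n\geq 3$, and $g_0$ is a complete metric on $M$. We write $\cR$ for the space of smooth metrics that equal $g_0$ outside a compact set, with the direct limit of the $C^\infty$-topologies. If $M$ is closed, this is the space of all metrics.

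\subsection{Dirac operators and their indices}

Let $\Cl_n$ be the real Clifford algebra with odd generators $e_j = -e_j^*$, with $e_j^2=-1$. Let $A$ be a unital real $C^*$-algebra, with a homomorphism from $\pi_1(M)$ to its unitary group. We assume that \emph{the image of $\pi_1(M)$ spans a dense subspace of $A$}. The main examples are $\R$, and the reduced and maximal $C^*$-algebras of quotients of $\pi_1(M)$. With $P$ the spin structure of $(M,g_0)$ and $\tilde M$ the universal cover, set
\[
S := (P\times_{\Spin(n)}\Cl_n)\otimes(\tilde M\times_{\pi_1(M)} A).
\]
The square integrable half-densities with values in $S$ form a graded Hilbert $\Cl_n\otimes A$-module $H$.

For $g\in\cR$, let $b_g$ be the positive, $g_0$-symmetric automorphism of $TM$ that takes $g_0$-orthonormal frames to $g$-orthonormal frames. It identifies the spinor bundles of the two metrics \cite{BG}. The twisted Dirac operator $D_g$ thus becomes an odd, regular, self-adjoint operator on $H$, whose domain does not depend on $g$. We study the space
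\[
\Rinv := \{g \in \cR;\ D_g \text{ has a bounded inverse}\}.
\]

The operator $D_{g_0}$ is \emph{invertible at infinity} if there is a $b>0$ such that
\[
\langle D_{g_0}u,D_{g_0}u\rangle \geq 4b^2\langle u,u\rangle
\]
for all $u\in\Gamma_c^\infty(S)$ supported outside some fixed compact set. This is automatic if $M$ is closed. Under this condition, define
\begin{equation}\label{eq Fg}
F_g := \kappa(D_g)D_g\kappa(D_g), \qquad \kappa(t) := \max(b,|t|)^{-1/2}.
\end{equation}
Then $F_g^2-1$ is compact; compare \cite{GL, HPS}. Indeed, $D_g^2+f\geq 3b^2$ for a suitable $f\in C_c^\infty(M)$, and adding $f$ changes the resolvent of $D_g^2$ by a compact operator. So $(H,F_g)$ is a Kasparov module. Its class
\[
\ind(D)\in KO_n(A)
\]
is independent of $g\in\cR$. For closed $M$, it is the $\alpha$-invariant $\alpha(M)$ if $A=\R$, and the Rosenberg index \cite{Rosenberg} if $A$ is a group $C^*$-algebra.

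\subsection{The classification theorem}

View $(\Cl_{n+1}\otimes A)^k$ as a graded Hilbert $\Cl_n\otimes A$-module. The grading operator followed by right multiplication by $e_{n+1}$ is an odd, self-adjoint unitary on this module. Let $\cJ_n(A)$ be the direct limit over $k$ of the spaces of odd, self-adjoint, invertible operators on $(\Cl_{n+1}\otimes A)^k$, where we stabilise by this unitary. It is a classifying space for real $K$-theory \cite{Karoubi, VanDaele}:
\[
\pi_k(\cJ_n(A)) = KO_{n+k+1}(A).
\]

\begin{theorem}[Classification of metrics with invertible Dirac operator]\label{thm main}
Suppose that $D_{g_0}$ is invertible at infinity. Then $\Rinv$ is nonempty if and only if $\ind(D)=0$ in $KO_n(A)$. In that case, $\Rinv$ is weakly homotopy equivalent to $\cJ_n(A)$, so that \eqref{eq intro} holds.
\end{theorem}

Let $\cK$ be the Banach space of odd, self-adjoint, compact operators on the module $H$. For a self-adjoint operator $T$, we write $G(T):=(T-i)^{-1}$, acting on the complexification. Most of the paper is spent on the following result.

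\begin{theorem}[Approximation by metrics]\label{thm approx}
Let $\DD$ be a closed disc of any finite dimension, let $z\mapsto (g_z,B_z)$ be a continuous map $\DD\to\cR\times\cK$, and let $\varepsilon>0$. There is a continuous family $(g'_z)_{z \in \DD}$ in $\cR$ such that
\[
\|G(D_{g'_z})-G(D_{g_z}+B_z)\|<\varepsilon
\]
for all $z$, and $g'_z=g_z$ whenever $B_z=0$.
\end{theorem}

Theorem \ref{thm approx} is proved in Sections \ref{sec necks} and \ref{sec tubes}, and Theorem \ref{thm main} is deduced from it in Section \ref{sec homotopy}.

\subsection{Special cases and consequences}

The existence part of Theorem \ref{thm main} extends the invertible case of \cite{ADH} to infinite covers.

\begin{corollary}\label{cor cover}
Let $M$ be closed, and let $\hat M\to M$ be a connected normal cover with group $\Gamma$. There is a $\Gamma$-invariant metric on $\hat M$ for which zero is not in the $L^2$-spectrum of the Dirac operator, if and only if the Rosenberg index in $KO_n(C^*_r\Gamma)$ vanishes.
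\end{corollary}
\begin{proof}
Take $A=C^*_r\Gamma$. Its representation on $\ell^2(\Gamma)$ is faithful, so $D_g$ has the same spectrum as the Dirac operator on $\hat M$.
\end{proof}

The next consequence concerns cylindrical ends, where the formula in \cite{HW} becomes the Atiyah--Patodi--Singer theorem. The index then determines the end up to deformation, and takes all conceivable values.

\begin{corollary}\label{cor relative}
Let $A=\R$, and let $M$ be closed, of dimension $4k-1$. Let $\Lambda=\Z$ if $k$ is even, and $\Lambda=2\Z$ if $k$ is odd. Then $\Rinv$ is nonempty, and the Gromov--Lawson relative index with respect to any base point is a bijection $\pi_0(\Rinv)\to\Lambda$. If $M$ bounds a compact spin manifold $W$, then the index of the complex Dirac operator on $W\cup (M\times[0,\infty))$, as a function of the metric on the cross-section, is such a bijection as well.
\end{corollary}

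This is proved at the end of Section \ref{sec homotopy}. Now recall that every finite-dimensional, graded $\Cl_n$-module $E$ has a class $[E]\in KO_n(\R)$, see \cite{ABS}. If $M$ is closed and $A=\R$, then the spectral subspace of $D_g$ for an interval $[-L,L]$ is such a module, and its class is $\alpha(M)$. There are no further restrictions.

\begin{theorem}[Prescribing the spectrum]\label{thm spectrum}
Let $M$ be closed, and $A=\R$. Let $E$ be a finite-dimensional, graded, orthogonal $\Cl_n$-module with $[E]=\alpha(M)$. Let $T$ be an odd, self-adjoint, $\Cl_n$-linear operator on $E$, and let $L>\|T\|$. Then there is a metric $g$ such that the restriction of $D_g$ to its spectral subspace for $[-L,L]$ is isomorphic to $(E,T)$.
\end{theorem}

This is proved in Section \ref{sec spectrum}. The complex Dirac operator is obtained from $D_g$ by tensoring with a complex spinor module, so the case $T=0$ gives the following.

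\begin{corollary}\label{cor kernel}
Every closed, connected spin manifold of dimension at least $3$ has metrics whose spaces of harmonic spinors have arbitrarily large dimension. Every dimension permitted by Clifford symmetry and the $\alpha$-invariant occurs.
\end{corollary}

For example, if $n=4$, then the complex dimensions of the spaces of positive and negative harmonic spinors can be any two nonnegative even numbers with difference $\hat A(M)$.

\begin{remark}
The condition $n\geq3$ is needed: every metric on $S^2$ is conformal to a round one, and so has an invertible Dirac operator. Our metrics come with no lower bound on scalar curvature, and we make no claims about the space of metrics of positive scalar curvature. For that space, the analogue of Corollary \ref{cor cover} is false \cite{Schick}.
\end{remark}

\section{Compact operators from necks}\label{sec necks}

We fix a family $(g_z,B_z)$ as in Theorem \ref{thm approx}. In this section we approximate $D_{g_z}+B_z$ by the Dirac operator on a manifold obtained by attaching necks to $M$. All estimates are uniform in $z$.

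\subsection{Comparing resolvents}

For the estimates, we tensor $S$ with a faithful complex Hilbert space representation of $\Cl_n\otimes A$. This does not change norms or spectra of operators. We are then dealing with spinors with values in a flat Hilbert bundle. Let $W^1$ be the domain of $D_{g_0}$ with the graph norm, and $W^{-1}$ its dual. By the Lichnerowicz formula and the Kato and Sobolev inequalities, $\|u\|_{W^1}$ controls $\|\nabla u\|_{L^2}$ and $\|u\|_{L^{2n/(n-2)}}$ on compact sets. So for measurable subsets $Y$ of a fixed compact set,
\begin{equation}\label{eq small set}
\|u\|_{L^2(Y)}\leq C\vol(Y)^{1/n}\|u\|_{W^1}.
\end{equation}

\begin{lemma}\label{lem small change}
Suppose that $g$ equals $g_z$ outside a fixed compact set, and that
\[
\tau := \|g-g_z\|_{C^0}+\|\nabla(g-g_z)\|_{L^n}
\]
is small enough. Then $\|D_g-D_{g_z}\|_{W^1\to L^2}\leq C\tau$, and $\|G(D_g+B)-G(D_{g_z}+B)\|\leq C\tau$ for $B$ in a fixed bounded subset of $\cK$.
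\end{lemma}
\begin{proof}
The first order coefficients of $D_g-D_{g_z}$ are bounded by $C|g-g_z|$, and the zeroth order term by $C(|g-g_z|+|\nabla(g-g_z)|)$. Now use H\"older's inequality and the resolvent identity.
\end{proof}

\begin{definition}
Suppose that two manifolds $M_1$ and $M_2$, with their spinor bundles, are identified over a common subset $X$. Self-adjoint operators $T_j$ on $L^2(M_j)$ are \emph{$\varepsilon$-close along $X$} if $\|G(T_1)-G(T_2)\|\leq\varepsilon$, where both resolvents are extended by zero to
\[
L^2(M_1\setminus X)\oplus L^2(X)\oplus L^2(M_2\setminus X).
\]
\end{definition}

\subsection{Elementary operators}

A \emph{framed cube} is a closed coordinate cube $Q\cong[0,1]^n$ in $M$, together with a smooth section of $P$ over $Q$ and a lift of $Q$ to $\tilde M$. Using these data and the Lebesgue half-density, we write the restriction of $u\in H$ to $Q$ as a function $u_Q\colon[0,1]^n\to\Cl_n\otimes A$. For framed cubes $Q$ and $Q'$, define the operator $T_{Q,Q'}$ by
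\[
(T_{Q,Q'}u)_Q := e_1\int_{[0,1]^n}u_{Q'},\qquad T_{Q,Q'}u := 0 \text{ outside } Q.
\]

\begin{lemma}\label{lem elementary}
The family $B_z$ can be approximated uniformly, in operator norm, by finite sums
\begin{equation}\label{eq elementary}
\sum_\alpha\beta_\alpha(z)\bigl(T_{Q_\alpha,Q'_\alpha}+T_{Q_\alpha,Q'_\alpha}^*\bigr).
\end{equation}
Here the $\beta_\alpha\geq0$ are continuous and vanish on an open neighbourhood $\mathcal{O}$ of $\{z;B_z=0\}$, and any two of the underlying coordinate cubes coincide or have disjoint interiors.
\end{lemma}
\begin{proof}
Up to a null set, $M$ is a countable union of framed cubes with disjoint interiors. Take finitely many of them, subdivide these dyadically, and let $\Pi$ be the projection onto the sections that are constant on each of the resulting cubes and zero elsewhere. Such projections tend to $1$ strongly, so $\Pi B_z\Pi\to B_z$ uniformly.

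The operator $\Pi B_z\Pi$ is a finite self-adjoint matrix over $\Cl_n^{\mathrm{odd}}\otimes A$. Changing the framing of $Q$ by a constant element of $\Spin(n)\times\pi_1(M)$, we can replace $e_1$ in the definition of $T_{Q,Q'}$ by any element $\pm e_{j_1}\cdots e_{j_l}\otimes\gamma$ with $l$ odd and $\gamma\in\pi_1(M)$. The nonnegative combinations of these are dense in $\Cl_n^{\mathrm{odd}}\otimes A$. This gives the approximation for each $z$. Patch these together with a partition of unity on $\DD$, using the zero operator where $\|B_z\|$ is small.
\end{proof}

Since $\|G(T+B)-G(T+B')\|\leq\|B-B'\|$, we may replace $B_z$ by \eqref{eq elementary}, and we do so. We keep the notation $\DD_0\subset\mathcal{O}$ for the zero set of the original family.

\subsection{Flat dumbbells}

Let $m$ be a large integer, and $N:=m^{2n}$. Constants in this section are independent of $m$. Choose pairwise distinct vectors $\tau_\alpha,\tau'_\alpha\in(0,1)^n$. For each $\alpha$ and all $p,q\in\{0,\dots,m-1\}^n$, consider the pair $\nu=(x,y)$ of points
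\begin{equation}\label{eq grid}
x=\frac{mp+q+\tau_\alpha}{m^2}\in Q_\alpha,\qquad y=\frac{mq+p+\tau'_\alpha}{m^2}\in Q'_\alpha.
\end{equation}
We call $x$ and $y$ the \emph{feet} of $\nu$. For each $\alpha$ there are $N$ pairs, and they become equidistributed in $Q_\alpha\times Q'_\alpha$. If $R:=cN^{-1/n}$ with $c>0$ small, then the $g_z$-balls of radius $4R$ around all feet are disjoint, and lie in their cubes.

Let $w_z$ be the density of the $g_z$-volume with respect to Lebesgue measure on the cubes, and $\omega:=\vol(S^{n-1})$. Define $\rho_\nu(z)\geq0$ by
\begin{equation}\label{eq rho}
\omega\,\rho_\nu(z)^{n-1}=N^{-1}\beta_\alpha(z)\sqrt{w_z(x)w_z(y)}.
\end{equation}
Then $\rho_\nu\leq\bar\rho:=CN^{-1/(n-1)}$, and
\begin{equation}\label{eq scales}
\bar\rho^{\,n-1}\leq CR^n,\qquad \bar\rho/R\to0\quad\text{as } m\to\infty.
\end{equation}

Write points of $\R^n=\R\times\R^{n-1}$ as $\xi=(s,v)$, let $o:=0$ and $o':=(1,0)$, and define the dumbbell
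\[
U(t,\eta):=\{|\xi-o|<t\}\cup\{0\leq s\leq1,\ |v|<\eta\}\cup\{|\xi-o'|<t\}.
\]
The group $O(n-1)$ acts on it through the variable $v$. Fix a sign $\varsigma\in\{\pm1\}$; it will be specified in Subsection \ref{sec surgery}.

\begin{lemma}\label{lem dumbbell}
For large $m$, there are an $\eta\in(0,\bar\rho)$, metrics $\hat g_z\in\cR$, and orientation preserving embeddings $\Phi_{\nu,z}\colon U(2R,\eta)\to M$ with disjoint images, continuous in $z$, with the following properties.
\begin{enumerate}
\item[(a)] The images, and the support of $\hat g_z-g_z$, lie in a compact set independent of $m$. We have $\|\hat g_z-g_z\|_{C^0}+\|\nabla(\hat g_z-g_z)\|_{L^n}\leq CR$, and the sets $\Phi_{\nu,z}(U(3\bar\rho,\eta))$ have total volume at most $C\bar\rho$.
\item[(b)] $\Phi_{\nu,z}^*\hat g_z=\ell_{\nu,z}(s)^2ds^2+|dv|^2$, where $\ell_{\nu,z}=1$ on the two balls.
\item[(c)] On the two balls, $\Phi_{\nu,z}$ is given by $g_z$-normal coordinates at the feet $x$ and $y$, for the frames obtained by applying $b_{g_z}$ to those of $Q_\alpha$ and $Q'_\alpha$.
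\item[(d)] Trivialise $\Phi_{\nu,z}^*S$ by the frame $(\ell_{\nu,z}^{-1}\partial_s,\partial_v)$ and the flat connection on the coefficients, so as to agree with the trivialisation over $Q_\alpha$ at $x$. Then at $y$, this is $\varsigma$ times the trivialisation over $Q'_\alpha$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the normal coordinates in (c), $g_z$ differs from the Euclidean metric by $O(|\xi|^2)$. Cut off this difference between the radii $3R$ and $4R$. This changes $g_z$ by $O(R)$ in $C^1$, and gives a metric $g^1_z$ that is Euclidean on the balls of radius $3R$.

Fix $z_0\in\DD$. Because $n\geq3$, the feet of each pair can be joined by an embedded arc, such that these arcs are disjoint, and meet the closed balls of radius $2R$ only in initial and final segments of the first coordinate axes. The homotopy class of each arc is chosen so that it lifts to a path between the given lifts of its feet. The arcs can be kept in a fixed compact set. Extend the charts on the two balls to an embedding along the arc. Inserting a full twist in the normal directions changes the sign in (d), so we can achieve (d) at $z_0$.

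By parametrised isotopy extension \cite{Palais} and contractibility of $\DD$, there are compactly supported diffeomorphisms of $M$, continuous in $z$ and equal to the identity at $z_0$, that carry the charts on the balls for $z_0$ to those for $z$. Apply these to the embeddings. Then precompose with maps $(s,v)\mapsto(s,0)+L_{\nu,z}(s)v$, with $L_{\nu,z}(s)$ linear and given by the Gram--Schmidt process. This makes the vectors $\partial_v$ orthonormal and orthogonal to $\partial_s$ along the axis, and changes nothing on the balls. We obtain embeddings $\Phi_{\nu,z}$ of $U(2R,2\eta)$ for small $\eta$. Property (d) persists by continuity.

The metric $\Phi_{\nu,z}^*g^1_z$ now differs from one of the form (b) by $O(|v|)$. Cut off the difference between $|v|=\eta$ and $|v|=2\eta$. For fixed $m$, this change is $O(\eta)$, has bounded derivative, and is supported in a set of volume $O(\eta^{n-1})$. As $N\bar\rho^{\,n}\leq C\bar\rho$, property (a) holds for small $\eta$.
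\end{proof}

\subsection{Many necks}\label{sec many necks}

Let $\sigma(s,v):=(-s,v)$. Fix a smooth function $f>0$ on $(0,\infty)$ with $f(t)=1$ for $t\geq2$ and $f(1/t)=t^2f(t)$. To attach a \emph{neck of radius $\rho\in(0,\bar\rho]$} to a dumbbell, remove the closed balls of radius $\rho/2$ around $o$ and $o'$, and identify
\begin{equation}\label{eq glue}
\xi\sim o'+\rho^2\sigma(\xi)/|\xi|^2\qquad\text{for } \rho/2<|\xi|<2\rho.
\end{equation}
This map is conformal, orientation preserving and $O(n-1)$-equivariant. Multiply the metric near each of the two centres by $f(t/\rho)^2$, with $t$ the distance to the centre. Then \eqref{eq glue} is an isometry, so we get a smooth, $O(n-1)$-invariant metric.

Write $\hat\xi:=\xi/|\xi|$. Up to a scalar, the derivative of \eqref{eq glue} is the product of the reflections along $\hat\xi$ and $e_1$, with lifts $\pm e_1\hat\xi\in\Spin(n)$. We glue $S$ by $\varsigma e_1\hat\xi$, in the trivialisation in Lemma \ref{lem dumbbell}(d).

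Let $0<\delta\leq\bar\rho^{\,2}$. Let $M'_z$ be obtained from $(M,\hat g_z)$ by attaching a neck of radius $\rho_\nu(z)$ for every $\nu$ with $\rho_\nu(z)\geq\delta$. Let $D'_z$ be its twisted Dirac operator. The manifolds $M$ and $M_z'$ share the complement $X'_z$ of the balls of radius $2\rho_\nu(z)$ around the feet of these necks.

\begin{proposition}\label{prop necks}
The operators $D'_z$ and $D_{\hat g_z}+B_z$ are $\varepsilon_m$-close along $X'_z$, where $\varepsilon_m\to0$ as $m\to\infty$, uniformly in $z$ and $\delta$.
\end{proposition}

We omit $z$ from the notation. Let $j$ run over the feet of the necks, let $j'$ be the foot paired with $j$, and let $\rho_j$ be the radius of their neck. On the ball of radius $R$ around $j$, we use centred Euclidean coordinates $\xi$ and the Euclidean half-density. We use the trivialisation in Lemma \ref{lem dumbbell}(d), multiplied by $\varsigma$ on the second ball. A section $\varphi$ is then given by a function $\varphi_j(\xi)$. Write $[\varphi]_j$ for the mean of $\varphi_j$ over the shell $R/2<|\xi|<R$.

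Set $J_j:=e_1$ if $j$ is the first foot of its pair, and $J_j:=-e_1=e_1^*$ otherwise. Define an operator $\Sigma_m$ on $L^2(M)$ by
\[
(\varphi,\Sigma_mu):=\sum_j\omega\rho_j^{n-1}\bigl([\varphi]_j,J_j[u]_{j'}\bigr).
\]

\begin{lemma}\label{lem Sigma}
We have $\|\Sigma_m\|\leq C$, and $\|\Sigma_m-B\|_{W^1\to W^{-1}}\to0$ as $m\to\infty$.
\end{lemma}
\begin{proof}
We have $|[\varphi]_j|\leq CR^{-n/2}\|\varphi_j\|_{L^2}$, so the first claim follows from \eqref{eq scales}. For the same reason, including the pairs with $\rho_\nu<\delta$ changes $\Sigma_m$ by at most $C\delta^{n-1}R^{-n}\to0$. So we include them.

Consider the terms for the first feet of the pairs belonging to one index $\alpha$; the terms for the second feet give the adjoint operator. In the trivialisations over $Q_\alpha$ and $Q'_\alpha$, neither these terms nor $T_{Q_\alpha,Q'_\alpha}$ involve $A$. So we may assume that the fibres are finite-dimensional. If $\varphi_{Q_\alpha}$ is continuous, then $[\varphi]_x=w(x)^{-1/2}\varphi_{Q_\alpha}(x)+o(1)$, uniformly in the foot $x$, and likewise for $u$ and $y$. By \eqref{eq grid} and \eqref{eq rho}, the terms in question then form a Riemann sum for $\beta_\alpha(\varphi,T_{Q_\alpha,Q'_\alpha}u)$, up to $o(1)$. As the operators are uniformly bounded, the convergence is uniform for $\varphi$ and $u$ in compact subsets of $L^2$. Rellich's lemma on the two cubes completes the proof.
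\end{proof}

\begin{proof}[Proof of Proposition \ref{prop necks}]
Write $\hat D:=D_{\hat g}$. By Lemmas \ref{lem small change} and \ref{lem dumbbell}(a), the operators $G(\hat D)$ and $G(\hat D+B)$ are uniformly bounded from $L^2$ to $W^1$, and from $W^{-1}$ to $L^2$. Below, $o(1)$ stands for a quantity that tends to zero as $m \to \infty$, uniformly in all other data.

Let $u$ be a smooth, compactly supported section over $M'$ with $\|(D'-i)u\|=1$. Define sections $\bar u$ and $h$ over $M$ as follows. They are zero on the balls $|\xi|<\rho_j$, and elsewhere
\[
\bar u:=f^{(n-1)/2}u,\qquad h:=f^{(n+1)/2}D'u.
\]
Here $f$ stands for $f(|\xi|/\rho_j)$, extended by $1$; it is bounded above and below on $|\xi|\geq\rho_j$. By conformal covariance, $\hat D\bar u=h$ outside the balls. The gluing condition reads
\begin{equation}\label{eq match}
\bar u_j(\xi)=\hat\xi J_j\bar u_{j'}(\sigma\xi)\qquad\text{for } |\xi|=\rho_j.
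\end{equation}
Since $\hat\xi^2=-1$, integration by parts gives, for all $\varphi\in W^1$,
\begin{equation}\label{eq parts}
(\hat D\varphi,\bar u)+\sum_j\int_{|\xi|=\rho_j}\bigl(\varphi_j(\xi),J_j\bar u_{j'}(\sigma\xi)\bigr)=(\varphi,h).
\end{equation}

We compare the sum in \eqref{eq parts} with $(\varphi,\Sigma_m\bar u)$, using three estimates. Fix $j$ and write $\rho=\rho_j$. Let $E_j^2$ be the integral of $|\bar u|^2+|h|^2$ over the balls of radius $R$ around $j$ and $j'$. Then $\sum_jE_j^2\leq C$.

First, the two annuli $\rho\leq|\xi|<R$ together are conformal to a piece of the cylinder $\R\times S^{n-1}$. A compactly supported spinor $\psi$ on the cylinder satisfies
\[
\|D\psi\|^2\geq\|\partial_t\psi\|^2+\tfrac{(n-1)^2}{4}\|\psi\|^2,
\]
and the right hand side controls the $L^2$-norm of $\psi$ on every slice. Apply this to $|\xi|^{(n-1)/2}\bar u$, cut off between the radii $R/2$ and $R$ on both sides. We obtain
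\begin{equation}\label{eq cylinder}
\int_{\rho<|\xi|<R/2}\frac{|\bar u_j|^2}{|\xi|}+\int_{|\xi|=\rho}|\bar u_j|^2\leq\frac{CE_j^2}{R}.
\end{equation}

Secondly, let $a_j(t)$ be the mean of $\bar u_j$ over the sphere $|\xi|=t$. We have
\[
\xi\hat D=-\sum_k\xi_k\partial_k+\sum_{k<l}e_ke_l(\xi_k\partial_l-\xi_l\partial_k),
\]
and rotational derivatives have mean zero over spheres. So $a_j'(t)$ is minus the mean of $\hat\xi h_j$. As $n\geq3$, it follows that
\begin{equation}\label{eq means}
|a_j(\rho)-[\bar u]_j|\leq C\int_{\rho<|\xi|<R}|h_j|\,|\xi|^{1-n}\leq C\rho^{1-n/2}E_j.
\end{equation}

Thirdly,
\begin{equation}\label{eq trace}
\int_{|\xi|=\rho}|\varphi_j-[\varphi]_j|^2\leq C\rho\int_{|\xi|<R}|\nabla\varphi_j|^2.
\end{equation}
To see this, note that for unit vectors $\theta$ and $t\in(R/2,R)$,
\[
|\varphi_j(\rho\theta)-\varphi_j(t\theta)|^2\leq C\rho^{2-n}\int_\rho^R|\nabla\varphi_j(t'\theta)|^2\,t'^{\,n-1}\,dt'.
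\]
Average over $\theta$ and $t$, and use the Poincar\'e inequality on the shell.

In the $j$th integral in \eqref{eq parts}, first replace $\varphi_j$ by $[\varphi]_j$. The integral becomes $\omega\rho^{n-1}([\varphi]_j,J_ja_{j'}(\rho))$. Then replace $a_{j'}(\rho)$ by $[\bar u]_{j'}$. By \eqref{eq cylinder}--\eqref{eq trace}, the total error is at most
\[
CE_j\bigl((\rho/R)^{1/2}\|\nabla\varphi_j\|_{L^2}+(\rho/R)^{n/2}\|\varphi_j\|_{L^2}\bigr).
\]
On the balls, the changes of trivialisation and density have uniformly bounded first derivatives. So we can sum over $j$, and find that
\begin{equation}\label{eq weak}
\|(\hat D+\Sigma_m)\bar u-h\|_{W^{-1}}\leq C(\bar\rho/R)^{1/2}=o(1).
\end{equation}

The section $G(\hat D)(h-i\bar u-\Sigma_m\bar u)$ is bounded in $W^1$, and by \eqref{eq weak} it differs from $\bar u$ by $o(1)$ in $L^2$. Lemma \ref{lem Sigma} therefore shows that $\|(\Sigma_m-B)\bar u\|_{W^{-1}}=o(1)$. Using \eqref{eq weak} again, we get
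\begin{equation}\label{eq almost resolvent}
\|\bar u-G(\hat D+B)(h-i\bar u)\|_{L^2}=o(1).
\end{equation}

On $X'$, we have $\bar u=u$ and $h-i\bar u=(D'-i)u$. Outside $X'$, both $u$ and $\bar u$ have norm $o(1)$, by \eqref{eq cylinder}. And $G(\hat D+B)$ has norm $o(1)$ on sections supported in $M\setminus X'$, by \eqref{eq small set} and duality. The sections $(D'-i)u$ are dense in the unit sphere of $L^2(M')$, so \eqref{eq almost resolvent} implies the claim.
\end{proof}

\section{Restoring the topology}\label{sec tubes}

In this section $m$ is fixed and $\delta$ tends to zero. Constants may depend on $m$, but not on $z$ or $\delta$.

\subsection{Surgery through a neck}\label{sec surgery}

Write $U:=U(2R,\eta)$ and $U_0:=U(3\bar\rho,\eta/2)$, with the metric $h_0:=\Phi_{\nu,z}^*\hat g_z$. Let $U^\rho$ be $U$ with a neck of radius $\rho$ attached. In $U^\rho$, the segment of the axis between the two feet closes up to a circle $c_\rho$ of fixed points of $O(n-1)$.

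All $O(n-1)$-manifolds below are obtained by spinning a surface with boundary, their orbit space. Away from the fixed points, an invariant metric has the form
\begin{equation}\label{eq warped}
k+r^2g_{S^{n-2}},
\end{equation}
with $k$ a metric on the orbit space; the isotropy group $O(n-2)$ rules out mixed terms. We call $r$ the \emph{orbit radius}. For small $\delta$ and $\rho\geq\delta$, the component $V^\rho$ of $\{r\leq\delta^2\}\subset U^\rho$ containing $c_\rho$ is a tubular neighbourhood $S^1\times D^{n-1}$.

The two choices of $\varsigma$ give the two spin structures along $c_\rho$, with its normal framing $\partial_v$. Exactly one of them extends over $D^2\times S^{n-2}$ when we do surgery on $V^\rho$. By continuity, it is the same one for all values of the parameters. \emph{We let $\varsigma$ be this sign.}

\begin{lemma}\label{lem surgery}
For small $\delta$, there are $O(n-1)$-invariant metrics $h_\rho$ on $U$, continuous in $(z,\rho)\in\DD\times[0,\bar\rho]$, that equal $h_0$ for $\rho=0$ and outside $U_0$, with the following properties.
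\begin{enumerate}
\item[(a)] If $\rho\leq\delta$, then $h_\rho=h_0$ outside the Euclidean $3\delta$-neighbourhood of the segment $[o,o']$. Inside this neighbourhood, $r\leq C\delta$.
\item[(b)] If $\rho\geq\delta$, then $U^\rho\setminus V^\rho$ is equivariantly isometric to the complement in $(U,h_\rho)$ of a compact set on which $r\leq2\delta^2$. The isometry lifts to the bundles $S$, and both it and its lift are the identity outside $U_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $\rho\in[\delta,\bar\rho]$, replace $V^\rho$ by $D^2\times S^{n-2}$, and call the result $\check U^\rho$. As a smooth $O(n-1)$-manifold, it does not depend on $z$. Extend the metric invariantly over $D^2\times S^{n-2}$ with $r\leq2\delta^2$. These conditions are convex, so the extension can be chosen continuously in $(z,\rho)$.

Consider the orbit spaces. That of $U$ is a simply connected region in a half-plane. To form that of $U^\rho$, one removes two half-discs and glues the two semicircles by a reflection. This gives the same region with one hole, bounded by $c_\rho$. The surgery fills this hole with a disc. So the orbit spaces of $\check U^\rho$ and $U$ are diffeomorphic relative to their outer parts. Choose the diffeomorphism so that it extends smoothly to the doubles along the axis. It then spins to an equivariant diffeomorphism $\check U^\rho\cong U$.

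For $\rho=\delta$, the whole construction takes place in the $3\delta$-neighbourhood of $[o,o']$, and we take the diffeomorphism to be the identity outside it. The manifolds $\check U^\rho$ form a smooth equivariant bundle over $[\delta,\bar\rho]$, constant outside $U_0$. So this diffeomorphism extends to an equivariant trivialisation that is the identity outside $U_0$. This defines $h_\rho$ for $\rho\geq\delta$. By the choice of $\varsigma$, the spin structure extends to $\check U^\rho$, and the flat bundle is trivial there. Since $U$ is contractible and $U\setminus U_0$ is connected, the lift in (b) exists.

For $\rho\leq\delta$, set $h_\rho:=h_0+\frac{\rho}{\delta}(h_\delta-h_0)$. Then $r^2$ is interpolated linearly, and (a) follows.
\end{proof}

Let $g'_z\in\cR$ be obtained from $\hat g_z$ by inserting $h_{\rho_\nu(z)}$ in the image of each $\Phi_{\nu,z}$. This metric depends continuously on $z$, although the manifolds $M'_z$ do not.

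\subsection{A Hardy inequality}

The following estimate requires no control of the metric $k$ in \eqref{eq warped}.

\begin{lemma}\label{lem Hardy}
On $(U,h_\rho)$ and on $U^\rho$, every smooth, compactly supported section $u$ of $S$ satisfies
\[
\int\frac{|u|^2}{r}\leq\frac{4}{(n-2)^2}\int r|Du|^2.
\]
\end{lemma}
\begin{proof}
First let $u$ vanish near the fixed point set. Dividing \eqref{eq warped} by $r^2$ gives the product of a surface and the unit sphere $S^{n-2}$. The square of the Dirac operator $D^\times$ of this product is at least that of the sphere, so at least $(n-2)^2/4$. This includes the case $n=3$: every circle orbit is isotopic, through orbits, to a small circle around the axis, so it has the bounding spin structure and trivial flat holonomy. The inequality is now the estimate $\|D^\times\psi\|\geq\frac{n-2}{2}\|\psi\|$ for $\psi=r^{(n-1)/2}u$, for which $D^\times\psi=r^{(n+1)/2}Du$.

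For general $u$, cut off between the distances $t$ and $2t$ from the fixed point set, which has codimension $n-1$. The derivative of the cutoff function contributes a term whose squared weighted norm is $O(t^{n-2})$. Let $t\downarrow0$.
\end{proof}

\begin{proposition}\label{prop tubes}
The operators $D'_z$ and $D_{g'_z}$ are $C/|\log\delta|$-close along a set containing
\[
X_z:=M\setminus\bigcup_\nu\Phi_{\nu,z}(U_0).
\]
\end{proposition}
\begin{proof}
Write $M_1:=M'_z$ and $M_2:=(M,g'_z)$, with Dirac operators $D_1$ and $D_2$ and resolvents $G_1$ and $G_2$. Apply Lemma \ref{lem Hardy} in each dumbbell, after multiplying by a fixed cutoff function in $C_c^\infty(U)$ that equals $1$ on $U_0$. For $u$ in the domain of $D_l$, this gives
\begin{equation}\label{eq weighted}
\int_{M_l\setminus X_z}\frac{|u|^2}{r}\leq C\|(D_l\pm i)u\|^2.
\end{equation}

Let $d$ be the distance in $M_1$ to the union of the circles $c_{\rho_\nu}$ for $\rho_\nu\geq\delta$, and the segments $\Phi_{\nu,z}([o,o'])$ for $\rho_\nu<\delta$. For small $\delta$, the set $\{d\leq\delta^{1/2}\}$ is disjoint from $X_z$. On this set $r\leq Cd$, because $|dr|\leq C$ on the dumbbells and necks in $M_1$. By Lemma \ref{lem surgery}, the set $\{d\geq\delta^{3/4}\}$ is shared by $M_1$ and $M_2$, and $r\leq C\delta^{3/4}$ on its complement in either manifold.

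Let $\chi$ be $0$ for $d\leq\delta^{3/4}$, be $1$ for $d\geq\delta^{1/2}$, and be affine in $\log d$ in between. Extend it by zero to $M_2$. Then $|d\chi|\leq C/(r|\log\delta|)$, and $r\leq C\delta^{1/2}$ on the support of $1-\chi$. So \eqref{eq weighted} and its adjoint give
\[
\|(1-\chi)G_l\|+\|G_l(1-\chi)\|\leq C\delta^{1/4}.
\]
For $u_l$ in the domain of $D_l$, we have
\[
(\chi u_1,D_2u_2)-(\chi D_1u_1,u_2)=(d\chi\cdot u_1,u_2).
\]
By the Cauchy--Schwarz inequality and \eqref{eq weighted}, the right hand side is at most $C|\log\delta|^{-1}\|(D_1-i)u_1\|\,\|(D_2+i)u_2\|$ in absolute value. This means that $\|\chi G_1-G_2\chi\|\leq C/|\log\delta|$. Finally,
\[
G_1-G_2=(1-\chi)G_1+(\chi G_1-G_2\chi)-G_2(1-\chi).\qedhere
\]
\end{proof}

\subsection{The approximation theorem}

\begin{proof}[Proof of Theorem \ref{thm approx}]
Write $\hat G:=G(D_{\hat g_z}+B_z)$ and $G':=G(D_{g'_z})$, and let $\Pi$ be multiplication by the indicator function of $X_z$. On this set, $g'_z=\hat g_z$ and all identifications above are the identity. Put $\varepsilon':=\varepsilon_m+C/|\log\delta|$, with the second term as in Proposition \ref{prop tubes}. That proposition and Proposition \ref{prop necks} give
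\[
\|\Pi(G'-\hat G)\Pi\|\leq\varepsilon',\qquad \|(1-\Pi)G'\|\leq\|(1-\Pi)\hat G\|+\varepsilon',
\]
and the same bound with $1-\Pi$ on the right. By \eqref{eq small set} and Lemma \ref{lem dumbbell}(a), the norms of $(1-\Pi)\hat G$ and $\hat G(1-\Pi)$ tend to zero as $m\to\infty$. So does $\|\hat G-G(D_{g_z}+B_z)\|$, by Lemma \ref{lem small change}. Choosing first $m$ large and then $\delta$ small, we make $\|G'-G(D_{g_z}+B_z)\|$ as small as we wish.

It remains to arrange that the metric is unchanged over $\DD_0$. For $z\in\mathcal{O}$, all $\rho_\nu(z)$ vanish, so $g'_z=\hat g_z$. Let $\lambda\colon\DD\to[0,1]$ be continuous, zero on $\DD_0$ and one outside $\mathcal{O}$. Replace $g'_z$ by $g_z+\lambda(z)(g'_z-g_z)$. This only affects $z\in\mathcal{O}$, where the required estimate follows from Lemma \ref{lem small change}.
\end{proof}

\section{The homotopy type}\label{sec homotopy}

We now assume that $D_{g_0}$ is invertible at infinity. We compare $\Rinv$ with the space
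\[
\cF:=\{(g,B)\in\cR\times\cK;\ D_g+B\text{ has a bounded inverse}\},
\]
and then identify $\cF$ by standard arguments in $K$-theory.

\subsection{Absorbing perturbations into the metric}

\begin{proposition}\label{prop h principle}
The map $\Rinv\to\cF$, $g\mapsto(g,0)$, is a weak homotopy equivalence. In particular, one of the two spaces is empty if and only if the other is.
\end{proposition}
\begin{proof}
Let $k\geq0$, and let $(g_z,B_z)$ be a map $D^k\to\cF$ with $B_z=0$ on $\partial D^k$. We deform it into $\Rinv$ relative to the boundary. Apply Theorem \ref{thm approx} to the family $(g_z,tB_z)$ over $D^k\times[0,1]$. This gives metrics $g_{z,t}$, equal to $g_z$ if $t=0$ or $z\in\partial D^k$.

For self-adjoint $T$ and $T'$, and bounded self-adjoint $K$,
\[
G(T+K)-G(T'+K)=\bigl(1-G(T+K)K\bigr)\bigl(G(T)-G(T')\bigr)\bigl(1-KG(T'+K)\bigr).
\]
Taking $K=(1-t)B_z$, we find that
\[
\|G(D_{g_{z,t}}+(1-t)B_z)-G(D_{g_z}+B_z)\|\leq(1+\|B_z\|)^2\varepsilon.
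\]
A self-adjoint operator $T$ has a bounded inverse if and only if $\|G(T)\|<1$. By compactness, $(g_{z,t},(1-t)B_z)$ therefore lies in $\cF$ if $\varepsilon$ is small. This is the required homotopy.
\end{proof}

\subsection{Invertible compact perturbations}

We write $\equiv$ for equality modulo compact operators. If $F$ is an odd, self-adjoint operator on a graded Hilbert $\Cl_n\otimes A$-module $H'$, with $F^2\equiv1$, let $\cJ(H',F)$ be the space of odd, self-adjoint, invertible operators $F'\equiv F$.

If $\tilde F$ has the same properties as $F$ and is close to it in norm, then $W:=2+(\tilde F-F)F$ is even and invertible, and $WF\equiv\tilde FW$. Its unitary part conjugates $F$ to $\tilde F$ modulo compact operators. Hence the spaces $\cJ(H',F)$ form a locally trivial bundle as $F$ varies.

\begin{lemma}\label{lem bounded}
The space $\cF$ is weakly homotopy equivalent to $\cJ(H,F_{g_0})$.
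\end{lemma}
\begin{proof}
The operator $D_g$ depends continuously on $g$ as a map $W^1\to L^2$. So $\kappa(D_g)$ and the operator $F_g$ in \eqref{eq Fg} are norm continuous in $g$, see \cite{Lesch}. The spaces $\cJ(H,F_g)$ thus form a bundle $\cF'$ over the convex set $\cR$, and $\cF'$ is weakly equivalent to its fibre.

The operator $D_g+B$ has a bounded inverse if and only if it is an isomorphism from the domain of $|D_g|^{1/2}$ to the dual of that space. Equivalently, $F_g+\kappa(D_g)B\kappa(D_g)$ is invertible. This defines a map $\cF\to\cF'$ over $\cR$. For each $g$, the linear map $B\mapsto\kappa(D_g)B\kappa(D_g)$ has dense image in $\cK$, and invertibility is an open condition. So by a partition of unity, a map from a disc to $\cF'$, lifted to $\cF$ over the boundary, can be approximated relative to the boundary by one that lifts. The linear homotopy between the two stays in $\cF'$. Hence $\cF\to\cF'$ is a weak equivalence.
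\end{proof}

A \emph{trivial pair} is a countably generated, graded Hilbert $\Cl_n\otimes A$-module $H'$ with an odd, self-adjoint unitary $F'$. Letting $e_{n+1}$ act as the grading operator followed by $F'$, we see that this is the same as a graded Hilbert $\Cl_{n+1}\otimes A$-module. Let $(H_0,F_0)$ be the trivial pair corresponding to $\ell^2\otimes\Cl_{n+1}\otimes A$. Kasparov's stabilisation theorem \cite{Kasparov} says that
\begin{equation}\label{eq stabilisation}
(H_0,F_0)\oplus(H',F')\cong(H_0,F_0)
\end{equation}
for every trivial pair. By density of finite matrices, $\cJ(H_0,F_0)$ is weakly equivalent to $\cJ_n(A)$.

\begin{lemma}\label{lem absorb}
For every trivial pair $(H',F')$, the spaces $\cJ(H,F_{g_0})$ and $\cJ(H\oplus H',F_{g_0}\oplus F')$ are homeomorphic.
\end{lemma}
\begin{proof}
By \eqref{eq stabilisation}, it is enough to split off a copy of $H_0$ from $H$ on which $F_{g_0}\equiv F_0$. Trivialise $S$ near a point $x_0$, with coordinates such that $dx^1$ acts as $e_1$ at $x_0$. Choose real bump functions $\varphi_j$ with disjoint supports converging rapidly to $x_0$, and then numbers $\lambda_j\geq b$ growing fast enough. Let $H_j$ be the submodule generated by $\varphi_j\cos(\lambda_jx^1)$ and $\varphi_j\sin(\lambda_jx^1)$. After normalising, these two generators are as close to orthonormal as we wish, and we orthonormalise them. With respect to the resulting basis, define
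\[
\sigma_j:=\begin{pmatrix}0&e_1\\-e_1&0\end{pmatrix}.
\]
Then $(H_j,\sigma_j)$ is a trivial pair, free of rank one over $\Cl_{n+1}\otimes A$, and we can arrange that $\lambda_j^{-1}D_{g_0}-\sigma_j$ has norm at most $2^{-j}$ on $H_j$.

The function $\phi(t):=t\kappa(t)^2$ satisfies $|\phi(\lambda_jt)\mp1|\leq2|t\mp1|$ for all $t\in\R$. Apply this on the $\pm1$-eigenspaces of $\sigma_j$. It follows that $F_{g_0}-\sigma_j$ has norm $O(2^{-j})$ on $H_j$. So $F_{g_0}-\bigoplus_j\sigma_j$ is compact on the complemented submodule $\bigoplus_jH_j\cong H_0$. As $F_{g_0}$ is self-adjoint, it commutes with the projection onto this submodule modulo compact operators.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
By Proposition \ref{prop h principle} and Lemma \ref{lem bounded}, we may replace $\Rinv$ by $\cJ(H,F_{g_0})$.

Suppose that $\ind(D)=0$. Homotopy of Kasparov modules agrees with operator homotopy up to degenerate modules \cite{Kasparov}. So there is a trivial pair $(H',F')$ such that $F_{g_0}\oplus F'$ is connected to an odd, self-adjoint unitary by a norm continuous path of odd, self-adjoint operators with square $\equiv1$. By local triviality along this path, $\cJ(H\oplus H',F_{g_0}\oplus F')$ is nonempty. So is $\cJ(H,F_{g_0})$, by Lemma \ref{lem absorb}.

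Conversely, suppose that $\cJ(H,F_{g_0})$ is nonempty. Taking the sign of one of its elements gives an odd, self-adjoint unitary $F_1\equiv F_{g_0}$. So $\ind(D)=0$. And by Lemma \ref{lem absorb} and \eqref{eq stabilisation},
\[
\cJ(H,F_{g_0})\cong\cJ(H\oplus H_0,F_1\oplus F_0)\cong\cJ(H_0,F_0),
\]
which is weakly equivalent to $\cJ_n(A)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor relative}]
As $KO_{4k-1}(\R)=0$, the space $\Rinv$ is nonempty. In these dimensions, odd, self-adjoint $\Cl_n$-linear operators correspond to self-adjoint operators on an ungraded Hilbert space, which is real for even $k$ and quaternionic for odd $k$. The components of $\cJ(H,F_{g_0})$ are then classified by the relative dimension of the negative spectral subspaces, which takes all integer values. This relative dimension is the spectral flow. Since $\cR\times\cK$ is convex, spectral flow from a base point is a locally constant function on $\cF$. By Proposition \ref{prop h principle} and Lemma \ref{lem bounded}, the complex spectral flow is therefore a bijection $\pi_0(\Rinv)\to\Lambda$.

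Up to sign, the spectral flow between two metrics equals the index on the cylinder joining them \cite{APS}, which is their relative index. By the relative index theorem \cite{GL}, it also equals the difference of the corresponding indices on $W\cup(M\times[0,\infty))$. These lie in $\Lambda$, so the last claim follows.
\end{proof}

\section{Prescribing the spectrum}\label{sec spectrum}

In this section, $M$ is closed and $A=\R$. Let $(E,T)$ and $L$ be as in Theorem \ref{thm spectrum}. We first realise $(E,T)$ by a perturbation of $D_{g_0}$, and then by a metric.

\begin{lemma}\label{lem finite rank}
There are an isometric embedding $E\subset H$ of graded modules and an operator $B\in\cK$, such that $D_{g_0}+B=T\oplus T'$ on $E\oplus E^\perp$, where $T'$ has no spectrum in $(-L-2,L+2)$.
\end{lemma}
\begin{proof}
We use two facts from the classification of Clifford modules \cite{ABS}. A graded $\Cl_n$-module has class zero if and only if it extends to a graded $\Cl_{n+1}$-module. And if it does so and is nonzero, then it contains every irreducible graded $\Cl_n$-module.

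Let $E_\mu$ be the spectral subspace of $D_{g_0}$ for $[-\mu,\mu]$, with $\mu\geq L+2$. For every eigenvalue $\lambda>0$, the sign of $D_{g_0}$ makes the sum of the eigenspaces for $\pm\lambda$ a graded $\Cl_{n+1}$-module. So $E$ embeds in $E_\mu$ for large $\mu$. As $[E_\mu]=\alpha(M)=[E]$, the orthogonal complement of $E$ in $E_\mu$ carries an odd, self-adjoint, $\Cl_n$-linear unitary $F'$. Let $B$ be $(T\oplus(L+2)F')-D_{g_0}$ on $E_\mu$, and zero on $E_\mu^\perp$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm spectrum}]
Let $V$ be the vector space of odd, self-adjoint, $\Cl_n$-linear operators on $E$. Choose $s>0$ with $\|T\|+2s<L$, and let $\DD:=\{z\in V;\|z\|\leq s\}$. Extend each $z$ by zero on $E^\perp$. Apply Theorem \ref{thm approx} to the family $(g_0,B+z)$, with $B$ as in Lemma \ref{lem finite rank}, to obtain metrics $g'_z$.

The operators $D_{g_0}+B+z$ have no eigenvalues with absolute value in $[L-s,L+1]$. Their spectral projection for $[-L,L]$ is the projection $\Pi$ onto $E$. So for small $\varepsilon$, the spectral projections $\Pi_z$ of $D_{g'_z}$ for $[-L,L]$ are continuous in $z$. As $\varepsilon\to0$, they tend to $\Pi$, and $D_{g'_z}\Pi_z$ tends to $(T+z)\oplus0$, uniformly in norm. The maps
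\[
I_z:=\Pi_z(\Pi\,\Pi_z|_E)^{-1/2}\colon E\to\operatorname{im}(\Pi_z)
\]
are even, $\Cl_n$-linear, unitary isomorphisms, close to the inclusion of $E$. Hence $T(z):=I_z^*D_{g'_z}I_z$ is a continuous map $\DD\to V$, and $\|T(z)-T-z\|\leq s$ for small $\varepsilon$.

By Brouwer's theorem, the map $z\mapsto z+T-T(z)$ from $\DD$ to itself has a fixed point $z$. Then $T(z)=T$, so $g=g'_z$ has the required property.
\end{proof}

\end{document}
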